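\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmrk}[theorem]{Remark}
\newcommand\F{\mathbb F}
\newcommand\N{\mathbb N}
\newcommand\R{\mathcal R}
\newcommand\B{\mathcal B}
\newcommand\X{\mathcal X}
\newcommand\Ex{\mathbb E}
\newcommand\cone{\overline{\Gamma}{}^*_E}
\DeclareMathOperator\st{st}

\begin{document}
\title[The almost entropic cone is not computable]{The almost entropic cone and network coding capacity are not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polymatroid is almost entropic if it is a limit of joint entropy functions. We prove that no algorithm can enumerate the matroids which are not almost entropic. It follows that neither the almost entropic cones nor the capacities of network coding problems can be computed to a prescribed accuracy. It also follows that no effective method for proving information inequalities, such as the copy lemma, describes these cones. In the proof we encode a subgroup test of Bowen, Chapman, Lubotzky and Vidick in linear equations between entropies. Most of the paper is spent on recovering a finite set with permutations from a solution. This requires a structure theorem for pseudofinite measure algebras.
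\end{abstract}
\maketitle

\section{Introduction}
\subsection{Almost Entropic Representations}
We study representations of matroids and polymatroids by random variables.

\begin{defn}
A \emph{polymatroid} on a finite set $E$ is a monotone submodular function $h:2^E\to\mathbb R$ with $h(\emptyset)=0$. A matroid is identified with its rank function. We call $h$ \emph{entropic} if there are finitely valued random variables $(Z_i)_{i\in E}$ with $h(A)=H((Z_i)_{i\in A})$ for all $A$, and \emph{almost entropic} if it is a limit of entropic polymatroids.
\end{defn}

The almost entropic polymatroids on $E$ form a closed convex cone $\cone$, and the linear inequalities valid on it are the \emph{information inequalities} \cite{Yeu08}. A $c$-arrangement over a finite field yields random variables whose entropies are proportional to the rank function of its matroid. Almost entropic representability is thus what becomes of multilinear representability when one gives up linearity and allows limits. It is the notion that governs the capacity of networks \cite{CG08}.

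Listing probability distributions approximates $\cone$ from the inside. The search for new information inequalities, begun by Zhang and Yeung \cite{ZY98}, aims to approximate it from the outside. The basic question is whether the two approximations can be made to meet.

\begin{prob}\label{prob}
Given $E$, a linear form $\ell$ with integer coefficients and a rational $\varepsilon>0$, compute $\max\{\ell(h): h\in\cone,\ h(E)\le1\}$ up to an error of $\varepsilon$.
\end{prob}

Our main result shows that they cannot.

\begin{theorem}\label{thm:main}\
\begin{enumerate}[(a)]
\item The set of matroids that are not almost entropic is not recursively enumerable.
\item For every recursively enumerable family of information inequalities with rational coefficients, some matroid satisfies all of them and is not almost entropic.
\item No algorithm solves Problem~\ref{prob}.
\end{enumerate}
\end{theorem}

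Part (b) applies to the inequalities obtained by iterating the copy lemma or the maximum entropy method. Whether these methods describe the whole cone is recorded as open in \cite{Csi25}. By (b), they do not.

An \emph{index coding problem} consists of a finite set $E$ of messages and a list of receivers $(i,A)$ with $i\in E$ and $A\subseteq E\setminus\{i\}$. A code over an alphabet $[q]$, $q\ge2$, assigns a codeword to each vector in $[q]^E$. For each receiver, the codeword and the coordinates in $A$ must determine coordinate $i$. The \emph{broadcast rate} is the infimum of $\log_q(\text{number of codewords})$ over all $q$ and all codes.

\begin{theorem}\label{thm:index}
No algorithm computes the broadcast rate of a given index coding problem up to a given error $\varepsilon>0$. The same holds if a vanishing probability of decoding error is allowed.
\end{theorem}

An index coding problem is a network with independent sources and a single bottleneck link, and its coding capacity is the reciprocal of the broadcast rate. Hence the capacity of networks cannot be approximated by an algorithm either.

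\subsection{Related Work}
K\"uhne and Yashfe proved that multilinear representability of matroids is undecidable \cite{KY19}, and later did the same for entropic and almost multilinear representability \cite{KY22}. Li proved that the exact solvability of networks and conditional independence implication are undecidable \cite{Li23}. These results do not settle the computability of capacity, a question which goes back at least to \cite{CDFZ06}.

The closest earlier result is Yashfe's theorem that membership in $\cone$ is undecidable \cite{Yas25}. His reduction starts from the word problem. Non-representability is then witnessed by a finite derivation in a group, so the negative instances can be enumerated, and an approximation algorithm is not excluded. Theorem~\ref{thm:main} needs a reduction in the opposite direction. From entropies that are only approximately correct, one has to produce a finite object whose size has no computable bound.

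Several ingredients are borrowed. The use of three linked copies to obtain a modular lattice follows the treatment of tensor products with $U_{2,3}$ in \cite{BGI25}, together with the extraction argument of \cite{MMRV02}. Yashfe \cite{Yas25} uses related extension properties to recover a group. Section~\ref{sec:boolean} adapts dependent random choice \cite{FS11} and arguments for approximate groups and rings \cite{BKT04,Tao08}. Lemma~\ref{lem:stable} is a Boolean-valued form of the self-correction in \cite{BLR93,Far98}. Lemma~\ref{lem:rule} is modelled on the Lipschitz maps without approximate fixed points of Lin and Sternfeld \cite{LS85}. The passage from matroids to index coding follows \cite{AHL08,ESG10,BKL11}.

\subsection{Subgroup Tests}
We reduce from the following problem, introduced in \cite{BCLV24}.
\begin{description}
\item[Instance] A finite set $S$ and a probability distribution on finitely many \emph{challenges}. A challenge is a finite subset $K$ of the free group $F(S)$ together with a list of accepted subsets of $K$.
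\item[Question] The \emph{value} of an action of $F(S)$ on a nonempty finite set is the probability that $K\cap\operatorname{Stab}(i)$ is accepted, for a random challenge and a uniformly random point $i$. Is the supremum of these values equal to $1$?
\end{description}
The next theorem rests on a strengthening of $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNV20}.

\begin{theorem}[\cite{BCLV24,BCV25}]\label{thm:tests}
There is an algorithm which assigns to each Turing machine a subgroup test whose answer is positive if and only if the machine halts.
\end{theorem}

\subsection{Structure of the Paper}
Section~\ref{sec:outline} sketches the argument and Section~\ref{sec:pre} fixes the tools. In Section~\ref{sec:system} we translate a test into linear equations between entropies. Sections~\ref{sec:ring} to~\ref{sec:loeb} turn a solution successively into a ring, a measure algebra and a finite action. Theorems~\ref{thm:main} and~\ref{thm:index} are deduced in Section~\ref{sec:proof}.

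\section{Outline of the Proof}\label{sec:outline}
An action on a finite set $\Omega$ gives permutation matrices on $\F_2^\Omega$, and relations between matrices can be expressed by entropies through a von Staudt construction. This forgets the basis $\Omega$. To remember it, we add a uniformly random diagonal matrix $b$. It plays two parts: it is an operator applied to random data, and it is itself a random variable with $|\Omega|$ bits of entropy. Our equations say that sums, products and conjugates of such matrices need no more entropy than $b$ does.

Suppose now that the equations have an almost entropic solution. We apply one value of $b$ to very many independent samples of the data. On the scale of these samples the entropy of $b$ is negligible, and all values of $b$ become elements of a single ring with a rank metric. A nonlinear identity ensures that they do not all become the same element.

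On the scale of $b$, the equations say that this family of ring elements hardly grows under addition and multiplication. A sum-product argument shows that it generates a Boolean algebra which is \emph{pseudofinite}: it is an ultraproduct of finite metric spaces that satisfy the axioms of a measure algebra approximately.

It remains to find the atoms of this algebra. They can be much smaller than the error in the axioms, so they cannot be reached by halving sets repeatedly. Instead we let partitions compete in a finite game, and show that the game would have no Nash equilibrium if every partition could be refined. The atoms form the required finite set.

\section{Preliminaries}\label{sec:pre}
\subsection{Polymatroids}
Logarithms have base $2$ and commas denote unions. Put $h(A|B)=h(A,B)-h(B)$ and $h(A;B|C)=h(A|C)-h(A|B,C)$. We write $A\preceq B$ if $h(A|B)=0$, and $A\equiv B$ if $A\preceq B\preceq A$. A statement holds \emph{given} $C$ if it holds for $h(\cdot|C)$. We often use that $Z\preceq A$ and $Z\preceq B$ imply $h(Z)\le h(A;B)$.

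\begin{lemm}[Ahlswede--K\"orner; see {\cite{MMRV02}, \cite[Section 3]{BFP23}}]\label{lem:AK}
Let $h\in\cone$ and $A,Z\subseteq E$. Then $h$ has an almost entropic extension by an element $W$ such that $W\preceq A$ and $h(A'|W)=h(A'|Z)$ for all $A'\subseteq A$.
\end{lemm}

\begin{lemm}[Mat\'u\v s \cite{Mat07}]\label{lem:expansion}
An integer polymatroid is almost entropic if and only if its free expansion, a matroid computable from it, is almost entropic.
\end{lemm}

We also use the method of types \cite[Chapter 2]{CK11}. Give $[N]$ the uniform measure, so that functions on $[N]$ are random variables. Fix such a function $Z$. The number of functions $Y$ for which $(Y,Z)$ has a prescribed attainable law is $2^{NH(Y|Z)}$, up to a factor $(N+1)^n$, where $n$ is the size of the joint alphabet. There are at most $(N+1)^n$ such laws.

\subsection{Frames}
A \emph{frame} in a modular lattice with $0$ consists of elements $f_1,\dots,f_4$ and $f_{ij}=f_{ji}$ with the following properties, for distinct $i,j,k$. First, $f_i\wedge\bigvee_{j\ne i}f_j=0$. Second, $f_{ij}$ belongs to
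\[\R_{ij}=\{y: y\wedge f_j=0,\ y\vee f_j=f_i\vee f_j\}.\]
Third, $f_{ij}*f_{jk}=f_{ik}$, where $y*z=(y\vee z)\wedge(f_i\vee f_k)\in\R_{ik}$ for $y\in\R_{ij}$ and $z\in\R_{jk}$.

By a theorem of von Neumann, valid in every modular lattice \cite{vN60,Fre80}, the set $\R=\R_{12}$ is an associative ring with zero $f_1$, unit $f_{12}$ and operations
\begin{align*}
y+z&=\big[(f_{31}*y)\vee\big((z\vee f_3)\wedge(f_2\vee f_{13})\big)\big]\wedge(f_1\vee f_2),\\
yz&=(y*f_{23})*(f_{31}*z).
\end{align*}
For example, if $V$ is a vector space over $\F_2$, the four summands of $V^4$ and their diagonals form a frame. Its ring consists of the graphs of the endomorphisms of $V$, acting on the right.

For $y\in\R_{ij}$ and $u\le f_i$ put $y(u)=(u\vee y)\wedge f_j$. For $y\in\R$ and $u\le f_1$ put $u\cdot y=f_{21}(y(u))\le f_1$. In the example this is the image of $u$ under $y$.

\begin{lemm}\label{lem:action}
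The map $u\mapsto u\cdot y$ preserves existing suprema, and
\[u\cdot0=0,\quad u\cdot1=u,\quad u\cdot(yz)=(u\cdot y)\cdot z,\quad u\cdot(y+z)\le u\cdot y\vee u\cdot z.\]
If $f_1\cdot y=0$, then $y$ is the zero of $\R$. If $\dim$ is a monotone valuation on the lattice with $\dim0=0$, then $\dim(u\cdot y)\le\dim u$.
\end{lemm}
\begin{proof}
Let $y\in\R_{ij}$, $u\le f_i$ and $v\le f_j$. Modularity gives $y(u)\vee y=u\vee y$ and $(y\vee v)\wedge f_j=v$. Hence
\begin{equation}\label{eq:adj}
y(u)\le v\iff u\le y\vee v,
\end{equation}
so $y(\cdot)$ preserves suprema. The same identities give $\dim y(u)=\dim(u\vee y)-\dim y\le\dim u$ and $f_{21}(f_{12}(u))=u$. Clearly $u\cdot0=0$. If $f_1\cdot y=0$, then $f_1\le y$ by \eqref{eq:adj}, and so $y=f_1$.

For $z\in\R_{jk}$, modularity gives $(y*z)(u)=(u\vee y\vee z)\wedge f_k=z(y(u))$. Together with $f_{23}*f_{31}=f_{21}$ this proves the product rule.

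For the sum let $v=y(u)\vee z(u)$ and $u_3=f_{13}(u)$. Put $y'=f_{31}*y$ and $z'=(z\vee f_3)\wedge(f_2\vee f_{13})$. Since $y'(u_3)=y(u)$, we have $u_3\le y'\vee v$. Moreover
\[z'\vee v=(z\vee f_3\vee v)\wedge(f_2\vee f_{13})\ge(u\vee u_3)\wedge f_{13}.\]
Thus $y'\vee z'\vee v\ge(u\vee u_3)\wedge(f_{13}\vee u_3)\ge u$. Intersecting with $f_1\vee f_2$ gives $u\le(y+z)\vee v$, and \eqref{eq:adj} finishes the proof.
\end{proof}

\subsection{Ultrapowers}
We work in an ultrapower along a nonprincipal ultrafilter on $\N$, and use transfer, overspill and countable saturation as in \cite{Gol98}. We write $\st$ for the standard part, $\approx$ for equality up to an infinitesimal, and $o(N)$ for an infinitesimal multiple of $N$. On an internal family, such bounds are automatically uniform.

The elements of several structures below are classes of internal \emph{representatives}, which are identified when an internal distance between them is infinitesimal. A map into such a structure is \emph{internal} if it comes from an internal map to representatives. A subset is \emph{hyperfinite} if it has a hyperfinite set of representatives. By saturation, hyperfinite subsets are metrically complete. If an internal map takes values in a hyperfinite subset, we can choose representatives from that subset internally, by minimizing the distance.

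\subsection{Marked Presentations}
\begin{defn}
A \emph{marked presentation} $\Pi$ consists of finite sets $S$ and $P$ and finitely many relations of two kinds. A \emph{set relation} is a polynomial over $\F_2$ in symbols $p^w$, where $p\in P$ and $w\in F(S)$. A \emph{fixing relation} is a pair $(p,w)$.

Let $F(S)$ act from the right on a nonempty finite set $\Omega$, let $\Omega_p\subseteq\Omega$ for $p\in P$, and read $p^w$ as the indicator function of $\Omega_pw$. A point violates a set relation if the polynomial is nonzero there. It violates $(p,w)$ if it lies in $\Omega_p$ and is moved by $w$. These data form an \emph{$\varepsilon$-model} if each relation is violated by at most $\varepsilon|\Omega|$ points. We call $\Pi$ \emph{sofic} if it has an $\varepsilon$-model for every $\varepsilon>0$.
\end{defn}

\begin{lemm}\label{lem:marked}
From a Turing machine one can compute a marked presentation which is sofic if and only if the machine halts.
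\end{lemm}
\begin{proof}
Take the test from Theorem~\ref{thm:tests}. For each word $w$ in a challenge introduce four new symbols $p_w,q_1,q_2,q_3$. Impose the fixing relation $(p_w,w)$ and the set relations $q_iq_i^w$ and $(1+p_w)\prod_i(1+q_i)$. In any finite action these are satisfied by the fixed set of $w$ and a proper $3$-colouring of its nontrivial cycles. Conversely, in an $\varepsilon$-model, $\Omega_{p_w}$ differs from the fixed set of $w$ in at most $5\varepsilon|\Omega|$ points. It remains to add, for each challenge of positive probability, the polynomial in the $p_w$ that expresses rejection.
\end{proof}

\section{Entropy Equations for a Marked Presentation}\label{sec:system}
Fix a marked presentation $\Pi$. The symbols $g\in S^{\pm1}$ and $p\in P$ are called \emph{constants}. Let $\Psi$ be the set of ring expressions
\[cb,\qquad cp\quad(p\in P),\qquad g^{-1}cg\quad(g\in S^{\pm1}).\]
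The symbols $a,b,c,d$ and $a_\psi,b_\psi$ for $\psi\in\Psi$ are called \emph{parameters}, and $t$ denotes the set of all parameters. Consider the following ring equations.
\begin{enumerate}[(R1)]
\item $1+1=0$, $gg^{-1}=1$ and $p^2=p$. Each set relation vanishes when $p^w=w^{-1}pw$, with a fixed order of the factors. Each fixing relation gives $pw=p=wp$.
\item $b^2=b$, $cb=bc$, $cp=pc$, $d=b+c$, $a_\psi=a+\psi$ and $b_\psi=a_\psi+b$.
\end{enumerate}
Regard the frame elements, constants and parameters as lattice generators. The frame axioms, membership of the constants and parameters in $\R$, and (R1), (R2) form a finite list of lattice equations. Let $\mathcal T$ be the set of all subterms of these equations and of the terms $\top=f_1\vee\dots\vee f_4$, $f_1\cdot b$, $f_1\cdot c$ and $f_1\cdot d$.

\begin{defn}
The ground set $E$ consists of the parameters, three further elements $\lambda^1,\lambda^2,\lambda^3$ for each $\lambda\in\mathcal T$, and one element for each Boolean function of four arguments $b,c,x,x'$. The functions $b$, $c$ and $b+c$ are identified with the parameters $b$, $c$ and $d$. Put $X=\{\top^1,\top^2,\top^3\}$. The system $\Sigma(\Pi)$ consists of the following linear equations for a polymatroid $h$ on $E$, where $\nu\ne\nu'$ range over $1,2,3$.
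\begin{enumerate}[(S1)]
\item Each parameter has rank $1$. Further $h(a,b,c)=h(t)=3$ and
\[h(b,d)=h(c,d)=h(b,c,d)=h(a_\psi,b_\psi)=2.\]
\item $h(\top^\nu)=4$, $h(\top^\nu,\top^{\nu'})=h(X)=8$ and $h(t,X)=h(E)=11$.
\item Given $t$, the following hold. We have $0^\nu\preceq\emptyset$ and $\lambda^\nu\preceq\top^\nu$, and each of $\lambda^1,\lambda^2,\lambda^3$ is $\preceq$ the union of the other two. If $\kappa$ is the term $\lambda\vee\mu$, then $\kappa^\nu\equiv(\lambda^\nu,\mu^\nu)$. If $\kappa$ is the term $\lambda\wedge\mu$, then $\kappa^\nu\preceq\lambda^\nu$, $\kappa^\nu\preceq\mu^\nu$ and $h(\lambda^\nu;\mu^\nu|\kappa^\nu,t)=0$. If $\lambda=\mu$ is one of the lattice equations, then $\lambda^\nu\equiv\mu^\nu$.
\item $\lambda^\nu\preceq X$ for every frame element or constant $\lambda$, and $i^\nu\preceq(i,X)$ for every parameter $i$. Also $(x,x')\preceq X$.
\item The Boolean functions satisfy every equation $h(A;B|C)=0$ that holds when $b,c,x,x'$ are independent uniform bits. Here $A=B$ is allowed. Moreover
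\[h(x\mid t,\,x+x',\,bx,\,cx',\,dx')=\tfrac14.\]
\item Given $t$, we have $bx\equiv(f_1\cdot b)^1$, $cx'\equiv(f_1\cdot c)^2$ and $dx'\equiv(f_1\cdot d)^2$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:equiv}
The system $\Sigma(\Pi)$ has an almost entropic solution if and only if $\Pi$ is sofic.
\end{theorem}
\begin{proof}[Proof of the ``if'' part]
Take an $\varepsilon$-model and put $V=\F_2^\Omega$. The constants act on $V$ as permutation matrices and diagonal projections. Let $a,b,c\in V$ be independent and uniform. Regard them as diagonal matrices, and define the other parameters by (R2). With the standard frame, each $\lambda\in\mathcal T$ becomes a subspace of $V^4$ that depends on $t$.

Independently choose two independent uniform linear functionals on $V^4$, and let the third functional be their sum. Let $\lambda^\nu$ consist of the subspace $\lambda$ and the restriction of the $\nu$-th functional to it. Let $x,x'\in\F_2^\Omega$ be the restrictions of the first two functionals to $f_1$, and evaluate Boolean functions coordinatewise.

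Divide all entropies by $|\Omega|$. Given $t$, the entropy of a set of restrictions of one functional is the expected dimension of the sum of the subspaces. With this, all equations are seen to hold, except those in (S3) that come from relations of $\Pi$. The value $\frac14$ in (S5) counts the coordinates where $b=c=0$. The two sides of a relation are graphs of matrices whose difference has rank $O(\varepsilon|\Omega|)$, so the remaining equations hold up to $O(\varepsilon)$. A limit point as $\varepsilon\to0$ is a solution.
\end{proof}

The converse is proved in the next three sections.

\section{From Entropies to a Ring}\label{sec:ring}
Fix an almost entropic solution $h$ of $\Sigma(\Pi)$.

\subsection{Configurations on Common Data}
By transfer there are internal random variables, with hyperfinite alphabets and rational probabilities, whose entropies are within an infinitesimal $\eta$ of $h$. Choose an infinite $m$ with $m\eta\approx0$. Let $Y$ be the tuple of all variables other than the parameters. Let $Y_1,\dots,Y_m$ be conditionally independent copies of $Y$ given $t$. For a part $A$ of $Y$ write $\vec A=(A_1,\dots,A_m)$. Then $H(\vec A|t)=mH(A|t)$, and (S2) gives
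\begin{equation}\label{eq:scales}
\begin{gathered}
H(\vec A)/m\approx h(A|t),\qquad H(\vec Y|t,\vec X)\approx0,\\
H(t,\vec X)\approx H(t)+\textstyle\sum_jH(X_j).
\end{gathered}
\end{equation}

Let $n$ be the size of the alphabet of $(t,\vec Y)$. Choose an infinite common multiple $N$ of the denominators of its probabilities with $n^2\log N=o(N)$. Fix a function $\vec X$ on $[N]$ with the correct law. A \emph{configuration} is a function $\tau=(t,\vec Y)$ on $[N]$ which has the correct law and extends this $\vec X$. Write $\tau_A$ for its components in a set $A$ of variables.

By the method of types and \eqref{eq:scales}, there are $2^{3N+o(N)}$ configurations. Moreover, for every set $A$ of parameters,
\begin{equation}\label{eq:count}
\begin{gathered}
\tau\mapsto\tau_A\text{ takes at most }2^{h(A)N+o(N)}\text{ values},\\
\text{and its fibres have size at most }2^{(3-h(A))N+o(N)}.
\end{gathered}
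\end{equation}

If $H(A|B,\vec X)\approx0$, then $\tau_A$ takes $2^{o(N)}$ values on each fibre of $\tau_B$. Keeping only a most frequent value in each fibre makes $\tau_A$ a function of $\tau_B$, and it shrinks any internal set of configurations by a factor of at most $2^{o(N)}$. We do this finitely many times, using (S1), (S4) and $m\eta\approx0$. The result is an internal set $T$ of $2^{3N-o(N)}$ configurations on which:
\begin{itemize}
\item any two of $\tau_b,\tau_c,\tau_d$ determine the third;
\item the components $\vec x$, $\vec x'$, and $\vec\lambda^\nu$ for frame elements and constants $\lambda$, do not depend on $\tau$;
\item for each parameter $i$, the components $\vec i^{\,\nu}$ depend only on $\tau_i$.
\end{itemize}
An internal subset of $T$ is \emph{large} if it has $2^{3N-o(N)}$ elements. For $T'\subseteq T$ and a parameter $i$, put $T'_i=\{\tau_i:\tau\in T'\}$.

\subsection{The Lattice}
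A finite entropic polymatroid can be extended repeatedly by elements equivalent to pairs of old ones, and by the elements from Lemma~\ref{lem:AK}. This gives a countable polymatroid that is closed under both operations. By transfer, the random variables on $[N]$, viewed as partitions, lie in an internal polymatroid $(U,H)$ on which both operations are internal maps.

In this subsection $\preceq$ and $\equiv$ refer to $\bar h=\st(H/m)$. By \eqref{eq:scales}, the three elements $\vec\top^\nu$ are pairwise independent for $\bar h$. Consider the triples $A=(A^1,A^2,A^3)\in U^3$ such that $A^\nu\preceq\vec\top^\nu$ and each entry is $\preceq$ the union of the other two. Order them entrywise by $\preceq$, and let $L$ be the resulting partially ordered set of equivalence classes. Pairwise independence shows that $\dim A:=\bar h(A^\nu)$ does not depend on $\nu$.

\begin{lemm}\label{lem:lattice}
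The set $L$ is a modular lattice with strictly increasing valuation $\dim$, and its operations come from internal maps on $U^3$. Every subset has a supremum, whose dimension is the supremum of the dimensions of its finite joins.
\end{lemm}
\begin{proof}
Joins are formed entrywise, and $\dim$ is clearly strictly increasing. Let $A,B\in L$ and put
\[\kappa=\dim A+\dim B-\dim(A\vee B)=\bar h(A^\nu;B^\nu).\]
The pair $Z=(A^2,B^3)$ has rank $\dim A+\dim B$. Given $A^1$, it is equivalent to $(A^3,B^3)$. Given $B^1$, it is equivalent to $(A^2,B^2)$. Both of these pairs are independent of $\vec\top^1$. Therefore
\[\bar h(A^1;Z)=\bar h(B^1;Z)=\bar h(A^1,B^1;Z)=\kappa.\]
Lemma~\ref{lem:AK}, applied to $\{A^1,B^1\}$ and $Z$, gives $W^1$ with $\bar h(W^1)=\bar h(A^1;W^1)=\bar h(B^1;W^1)=\kappa$. Thus $W^1$ lies below $A^1$ and $B^1$. If $W'$ also lies below both, then $\bar h(W^1,W')\le\kappa$, so $W'\preceq W^1$.

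Define $W^2$ and $W^3$ symmetrically. All three lie below $(A^1,A^2)$ and below $(B^1,B^2)$, so their joint rank is at most $2\kappa$. Any two of them already have rank $2\kappa$. Hence $W\in L$ is the meet of $A$ and $B$, and $\dim$ is a valuation. A lattice with a strictly increasing valuation is modular.

Given a subset of $L$, choose an increasing sequence of finite joins whose dimensions tend to the supremum of the dimensions of all finite joins. By saturation this sequence has an upper bound of exactly that dimension. This bound is the supremum of the subset.
\end{proof}

By (S3) and \eqref{eq:scales}, every $\tau\in T$ gives a map $\lambda\mapsto(\vec\lambda^1,\vec\lambda^2,\vec\lambda^3)$ from $\mathcal T$ to $L$. It respects joins, meets and the lattice equations. The frame and the constants do not depend on $\tau$. We thus obtain one ring $\R$ containing the constants, and an internal map $e_i:T_i\to\R$ for each parameter $i$, such that
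\begin{equation}\label{eq:roles}
\text{the constants and the }e_i(\tau_i)\text{ satisfy (R1) and (R2) for every }\tau\in T.
\end{equation}

\subsection{The Operators Vary}
\begin{prop}\label{prop:vary}
There is no large subset of $T$ on which $e_b(\tau_b)$, $e_c(\tau_c)$ and $e_d(\tau_d)$ are all constant.
\end{prop}
\begin{proof}
Suppose that $T'$ is such a subset and fix $\tau^*\in T'$. A star marks the components of $\tau^*$. Choose $\tau\in T'$ for which the joint law of $(\tau,\tau^*)$ is a most frequent one. The method of types gives $H(\tau|\tau^*)\ge3-o(1)$. Since $\vec X$ is part of $\tau^*$, it follows from \eqref{eq:scales} that $H(t;\tau^*)\approx0$.

Let $z$ be one of $bx,cx',dx'$. By (S6) and the choice of $T'$, we have $H(\vec z\,|\vec z^{\,*})+H(\vec z^{\,*}|\vec z)=o(m)$. Put $O_j=(t^*,(X_i)_{i\ne j})$. Given $(t,O_j)$, the variables $Y_i,Y_i^*$ with $i\ne j$ have infinitesimal joint entropy. The chain rule therefore gives
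\[\sum_{j=1}^m\big(H(z_j|z_j^*,t,O_j)+H(z_j^*|z_j,t,O_j)\big)=o(m).\]
Choose $j$ for which the summand is infinitesimal for all three choices of $z$.

By \eqref{eq:scales} for $\tau^*$ we have $H(X_j;O_j)\approx0$. Also $H(t;O_j|X_j)\le H(t;\tau^*)\approx0$ and $H(Y_j|t,X_j)\approx0$. So $\st H(\cdot|O_j)$ agrees with $h$ on $(t,Y_j)$. The three variables $z_j^*$ then extend $h$ by elements $Q=(Q_b,Q_c,Q_d)$ with
\[Q_b\preceq x,\qquad (Q_c,Q_d)\preceq x',\]
and with $Q_b\equiv bx$, $Q_c\equiv cx'$, $Q_d\equiv dx'$ given $t$. We show that no polymatroid extension of $h$ has these properties.

First, $h(bx|b,Q_b)=h(bx;t|b,Q_b)\le h(x;t|b)=0$. In the same way $cx'\preceq(c,Q_c)$ and $dx'\preceq(d,Q_d)$. Put $u=x+d$ and $v=x'+b$. The identities $bd=bu+bx=dv+dx'$ and $bc=cv+cx'$, together with (S5), give
\[bd\preceq(b,u,Q_b),\qquad bd\preceq(d,v,Q_d),\qquad bc\preceq(c,v,Q_c).\]
For $Z=(u,v,Q_b,Q_d)$ it follows that
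\[h(bd|Z)\le h(b;d|Z)\le h(b,v,Q_d\,;\,d,u,Q_b)\le h(b,x';d,x)=0.\]
Now $b=bc+bd$ and $u=(x+x')+v+c$. Hence $b$, and with it $x'$ and $x$, is $\preceq(c,v,x+x',Q)$. The pair $(c,v)$ is independent of $(x,x')$, and $Q\preceq(x,x')$. Therefore
\[x\preceq(x+x',Q)\preceq(t,\,x+x',\,bx,\,cx',\,dx'),\]
which contradicts the last equation in (S5).
\end{proof}

\section{From the Ring to a Measure Algebra}\label{sec:boolean}
\begin{defn}
A \emph{pseudofinite measure algebra} is a Boolean ring $\B$ with a strictly positive, finitely additive probability measure $\mu$ and a hyperfinite set $D$ of representatives. We require that addition and multiplication come from internal maps $D^2\to D$, and that $\mu$ is the standard part of an internal function on $D$.
\end{defn}
Such an algebra is complete for the metric $\mu(y+z)$, so it is a probability algebra in the usual sense. The aim of this section is the following statement.

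\begin{prop}\label{prop:algebra}
There are a pseudofinite measure algebra $\B$, a right action of $F(S)$ on $\B$ by internal measure-preserving automorphisms, and elements $p\in\B$ for $p\in P$, with the following properties. All set relations vanish, and for each fixing relation $(p,w)$, the word $w$ fixes every element below $p$.
\end{prop}

\subsection{An Approximate Ring}
An internal subset of $T_i$ is \emph{large} if it has $2^{N-o(N)}$ elements. By saturation, the intersection of a countable decreasing chain of large sets contains a large set. A subset of $\R$ is \emph{small} if it lies in a hyperfinite subset with $2^{o(N)}$ representatives. Sums and internal images of small sets are small.

\begin{lemm}\label{lem:drc}
Let $T'\subseteq T$ be large and let $i,j$ be parameters with $h(i,j)=2$. Consider the bipartite graph with edges $(\tau_i,\tau_j)$ for $\tau\in T'$. There is a large $T''\subseteq T'$ such that the vertices of $T''_i$ have a common neighbour, any two of them have $2^{N-o(N)}$ common neighbours, and each fibre of $T''\to T''_i$ has size $2^{2N-o(N)}$.
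\end{lemm}
\begin{proof}
Let $A\subseteq T'_i$ consist of the values whose fibre in $T'$ has at least half the average size. By \eqref{eq:count}, the set $A$ is large, and its vertices have degree at least $2^{-\zeta N}|T_j|$ for some infinitesimal $\zeta$. Choose an infinite $q$ with $q\zeta\approx0$. Let $A'$ be the set of common neighbours in $A$ of $q$ independent uniform elements of $T_j$. Its expected size is at least $2^{-q\zeta N}|A|$.

A pair with fewer than $2^{-3N/q}|T_j|$ common neighbours lies in $A'$ with probability at most $2^{-3N}$. The expected number of such pairs in $A'$ is thus less than $1$. For some outcome, deleting one vertex from each such pair leaves a large set. Let $T''$ be its preimage in $T'$.
\end{proof}

Write $e=e_b$, and put $\Delta(B')=e(B')+e(B')$ for $B'\subseteq T_b$. For $K\subseteq\R$, let $kK$ denote the $k$-fold sumset. Recall that $\R$ has characteristic $2$.

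\begin{lemm}\label{lem:cover}
There is a large $B\subseteq T_b$ such that every large $B'\subseteq B$ has these properties.
\begin{enumerate}[(a)]
\item The preimage of $B'$ in $T$ is large, and $e$ is not constant on $B'$.
\item For every standard $k\ge1$, the set $k\,e(B)$ lies in the sum of $\Delta(B')$ and a small set.
\end{enumerate}
\end{lemm}
\begin{proof}
Apply Lemma~\ref{lem:drc} successively to the pairs $(b,c)$, $(d,c)$ and $(b,c)$. This gives $T\supseteq T^1\supseteq T^2\supseteq T^3$. Put $B=T^3_b$.

(a) The preimage $T'$ of $B'$ is large by the bound on the fibres. Apply Lemma~\ref{lem:drc} to $T'$ and $(c,d)$. The common neighbour and the equation $d=b+c$ show that $e_c(T''_c)$ lies in a translate of $e(B')$. If $e$ were constant on $B'$, then $T''$ would contradict Proposition~\ref{prop:vary}.

(b) For $\sigma=(\beta_1,\delta_2,\beta_3)\in B\times T^2_d\times B$ put $s_\sigma=e(\beta_1)+e_d(\delta_2)+e(\beta_3)$. Fix $\sigma$. Choose $\beta\in B'$, and then successively common neighbours $\gamma,\gamma',\gamma''$, to obtain the following values of $(\tau_b,\tau_c,\tau_d)$:
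\[\begin{array}{lll}
(\beta,\gamma,\delta),&(\beta_1,\gamma,\delta_1)&\text{in }T^2,\\
(\beta',\gamma',\delta),&(\beta_2,\gamma',\delta_2)&\text{in }T^1,\\
(\beta',\gamma'',\delta''),&(\beta_3,\gamma'',\delta_3)&\text{in }T.
\end{array}\]
Adding the six instances of $b+c+d=0$ gives
\begin{equation}\label{eq:path}
e(\beta)+s_\sigma=e_d(\delta_1)+e(\beta_2)+e_d(\delta_3)+e_d(\delta'').
\end{equation}
There are $2^{4N-o(N)}$ choices. The quadruple $(\delta_1,\beta_2,\delta_3,\delta'')$ determines $\gamma,\gamma',\gamma''$, and then $\beta',\delta,\beta$ in turn. Hence these quadruples form a set $Z_\sigma$ of density $2^{-o(N)}$ in $T_d\times T_b\times T_d\times T_d$.

A maximal internal family of pairwise disjoint sets $Z_\sigma$ has $2^{o(N)}$ members. Every $Z_\sigma$ meets one of them, say $Z_{\sigma'}$, and then $s_\sigma\in\Delta(B')+s_{\sigma'}$ by \eqref{eq:path}. Since $B$ has a common neighbour in $T^2$, the set $e(B)$ lies in a translate of $e_d(T^2_d)$. This proves (b) for $k=3$, and hence for $k\le3$. Larger $k$ follow by induction, because $\Delta(B')\subseteq2e(B)$.
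\end{proof}

Put $C=e(B)$. Call a subset of $\R$ \emph{bounded} if it lies in the sum of $2C$ and a small set. By Lemma~\ref{lem:cover}, sums of bounded sets are bounded, and the notion does not change when $B$ is replaced by a large subset.

We will use two forms of the pigeonhole principle for an internal map $y:B'\to\R$ on a large set. If its image is small, then $y$ is constant on a large subset. If its image is bounded, then $y(\beta)+y(\beta')\in4C$ for all $\beta,\beta'$ in some large subset.

Write $[y,z]=yz+zy$. Call $y\in\R$ \emph{tame} if $Cy$ is bounded and $[C,y]$ is small. In this case $Ky$ is bounded and $[K,y]$ is small for every bounded $K$.

\begin{lemm}\label{lem:tame}
After replacing $B$ by a large subset, all elements of $C\cup P$ are tame, and $g^{-1}Cg$ is bounded for all $g\in S^{\pm1}$.
\end{lemm}
\begin{proof}
Start with the preimage of $B$ in $T$. Apply Lemma~\ref{lem:drc} successively to all pairs $(a_\psi,b_\psi)$ and to $(c,d)$, and call the result $T'$. By \eqref{eq:roles} and the existence of common neighbours, each set $e_{a_\psi}(T'_{a_\psi})$ lies in a translate of $C$. Likewise there are $\delta\in T_d$ and an internal injection $\iota:T'_c\to B$ with $e_c(\gamma)=e(\iota\gamma)+e_d(\delta)$.

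By \eqref{eq:count}, the triple $(\tau_a,\tau_b,\tau_c)$ takes $2^{3N-o(N)}$ values on $T'$. So for each $\beta$ in some large $B_1\subseteq B$, there are a value $\alpha$ and a large $G\subseteq T'_c$ such that $(\alpha,\beta,\gamma)$ occurs for all $\gamma\in G$. Put $B'=\iota(G)$, so that $\Delta(B')=e_c(G)+e_c(G)$.

Substitute $e(\beta)$ for $b$. Then each $\psi\in\Psi$ is an additive function of $c$. The equation $a_\psi=a+\psi$ shows that $\psi(\Delta(B'))$ is bounded. By (R2), the set $\Delta(B')$ commutes with $e(\beta)$ and with each $p$. Since $C$ lies in the sum of $\Delta(B')$ and a small set, $\psi(C)$ is bounded, and $[C,e(\beta)]$ and $[C,p]$ are small. Now replace $B$ by $B_1$.
\end{proof}

The tame elements form a subring, because $[q,yz]=[q,y]z+y[q,z]$. Conjugation by $F(S)$ preserves bounded sets and small sets, so it preserves this subring.

\subsection{Closing Up}
For a large $B'\subseteq B$ define
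\[r(B')=\bigvee_{y\in\Delta(B')}f_1\cdot y\ \in L.\]
Choose a decreasing chain of large sets $B_j\subseteq B$ such that $\dim r(B_{j+1})$ is within $1/j$ of the infimum over all large subsets of $B_j$. Replace $B$ by a large subset of $\bigcap_jB_j$. Then $r(B')$ is the same element $r$ for all large $B'\subseteq B$. By Lemmas~\ref{lem:cover}(a) and~\ref{lem:action}, we have $r\ne0$.

From now on $B$ and $C=e(B)$ are fixed. Let $\Lambda$ be the unital subring of $\R$ generated by all $F(S)$-conjugates of $C\cup P$. Its elements are tame.

\begin{lemm}\label{lem:support}\
\begin{enumerate}[(a)]
\item $r\cdot y\le r$ for all $y\in\Lambda\cup S^{\pm1}$.
\item $r\cdot[y,z]=0$ for all $y,z\in\Lambda$.
\item $r=\bigvee_{y\in\Delta(B')}r\cdot y$ for every large $B'\subseteq B$.
\end{enumerate}
\end{lemm}
\begin{proof}
(a) Note that $f_1\cdot z\le r$ for all $z\in4C$. For $y\in\Lambda$, pigeonholing gives a large $B'$ with $\Delta(B')y\subseteq4C$. Then $r\cdot y=\bigvee_{q\in\Delta(B')}f_1\cdot(qy)\le r$. For $g\in S^{\pm1}$, choose $B'$ with $g^{-1}\Delta(B')g\subseteq4C$ and use $f_1\cdot g^{-1}=f_1$.

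(b) We have $q[y,z]=[qy,z]+[q,z]y$, so $C[y,z]$ is small. Hence $\Delta(B')[y,z]=\{0\}$ for some large $B'$, and $r(B')\cdot[y,z]=0$.

(c) Fix $\beta_0\in B'$. Since $e(\beta_0)$ is tame, it commutes with $\Delta(B'')$ for some large $B''\subseteq B'$. For $\beta,\beta'\in B''$ put $y=e(\beta)+e(\beta')$ and $z=e(\beta)+e(\beta_0)$. Both lie in $\Delta(B')$. As $e(\beta)$ and $e(\beta)+y$ are idempotent,
\[y=y^2+[e(\beta),y]=y^2+zy+yz.\]
Therefore $f_1\cdot y\le r\cdot y\vee r\cdot z$. The left sides have supremum $r(B'')=r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Put $\mu(y)=\dim(r\cdot y)/\dim r$ for $y\in\R$. By Lemma~\ref{lem:action}, $\mu(y+z)$ is a pseudometric on $\R$, and $\R_r=\{y:r\cdot y\le r\}$ is a closed subring. On $\R_r$ we have $\mu(yz)\le\min(\mu(y),\mu(z))$, so $J=\{y:\mu(y)=0\}$ is an ideal of $\R_r$. Let $\B$ be the closure of the image of $\Lambda$ in $\R_r/J$.

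That image is commutative by Lemma~\ref{lem:support}(b). It has characteristic $2$ and is generated by idempotents. Hence $\B$ is a Boolean ring. Lemma~\ref{lem:action} gives $r\cdot(y\vee z)=r\cdot y\vee r\cdot z$ for $y,z\in\B$, where $y\vee z=y+z+yz$. If $yz=0$, then $r\cdot y\wedge r\cdot z$ is annihilated by both $y$ and $1+y$, so it is $0$. Thus $\mu$ is a strictly positive, finitely additive probability measure on $\B$.

We claim that $\B$ is hyperfinite. Let $D_j\subseteq\Lambda$ be the hyperfinite set of all elements $1+\prod_{i=1}^j(1+y_i)$ with $y_i\in4C$. In $\B$ these are the joins of $j$ elements of $4C$. We first show that
\[\varepsilon_j:=\sup_{y\in\Lambda}\operatorname{dist}(y,D_j)\longrightarrow0.\]
Otherwise there are $\varepsilon>0$ and $y_j\in\Lambda$ with $\operatorname{dist}(y_j,D_j)>\varepsilon$ for all $j$. Pigeonholing countably many times gives one large $B'$ with $\Delta(B')y_j\subseteq4C$ for all $j$. By Lemmas~\ref{lem:support}(c) and~\ref{lem:lattice}, there are $q_1,\dots,q_k\in\Delta(B')$ whose join has measure greater than $1-\varepsilon$. Then $y_k$ is within $\varepsilon$ of $\bigvee_iq_iy_k\in D_k$, a contradiction.

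A triple in $U^3$ represents an element of $\R$ exactly when finitely many internal quantities are infinitesimal. So saturation gives a hyperfinite $D\subseteq\R$ which, for every standard $j$, contains $D_j$ and lies within $\varepsilon_j+1/j$ of $D_j$. Its image lies in $\B$ and is dense and complete, so it equals $\B$. The ring operations lift to $D$ by choosing nearest points.

By Lemma~\ref{lem:support}(a), each $g\in S$ is a unit of $\R_r$. Conjugation by $g$ preserves $\mu$ and $\Lambda$, so it induces an internal measure-preserving automorphism of $\B$. The set relations hold by (R1). If $(p,w)$ is a fixing relation and $y\le p$, then $y=pyp$, and (R1) gives $w^{-1}yw=y$.
\end{proof}

\section{Pseudofinite Measure Algebras}\label{sec:loeb}
Let $\B$ be a pseudofinite measure algebra. By repeating representatives we may assume that $|D|$ is infinite. For a hyperfinite set $I$, let $2^I$ be the Boolean ring of its internal subsets. Homomorphisms are unital.

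\begin{theorem}\label{thm:loeb}
There are a hyperfinite set $I$ and a surjective internal homomorphism $\xi:2^I\to\B$.
\end{theorem}

We think of an internal homomorphism $2^I\to\B$ as a partition into hyperfinitely many parts. The theorem says that there is a finest one.

\subsection{Homomorphisms}
\begin{lemm}\label{lem:stable}
For every nonempty hyperfinite $I$ there is a hyperfinite set $\X(I)$ of internal maps $2^I\to D$ which represents exactly the internal homomorphisms $2^I\to\B$.
\end{lemm}
\begin{proof}
We need averages of internal families. Let $V$ be hyperfinite and let $f:V\to\B$ be internal. The function $q\mapsto\st\Ex_v\,\mu(qf(v))$, computed with the internal lift of $\mu$, is additive and dominated by $\mu$. Denote its density by $\int f\in L^\infty(\B)$. This average respects linear inequalities between indicator functions and uniform changes of variables. Approximating $\int g$ by simple functions shows that $\iint f(v)g(v')=\int f\cdot\int g$. Sums under an integral sign are taken in $\B$.

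Let $V=2^I$ and let $\varphi:V\to\B$ be internal. Put $\partial(u,v)=\varphi(u+v)+\varphi(u)+\varphi(v)$. The \emph{defect} of $\varphi$ is the largest measure of any of the elements $\partial(u,v)$, $\varphi(uv)+\varphi(u)\varphi(v)$ and $\varphi(I)+1$. We claim that a map of defect $\varepsilon$ is uniformly within $200\varepsilon$ of an internal homomorphism.

Put $f_u(v)=\varphi(u+v)+\varphi(v)$ and $M_u=\int f_u$. Since $f_u(v)+f_u(v')=\partial(u+v,v')+\partial(u+v',v)$, we have
\[2M_u(1-M_u)=\iint\big(f_u(v)+f_u(v')\big)\le2\iint\partial.\]
The event $G=\{\iint\partial\le\frac1{10}\}$ has measure at least $1-10\varepsilon$. On it, $\min(M_u,1-M_u)\le\frac15$. Define $\varphi_1(u)=G\cdot\{M_u>\frac12\}$. This map is internal, because $\varphi_1(u)$ is the unique $q\le G$ which maximizes $\st\Ex_v\,\mu(qf_u(v))-\frac12\mu(q)$. The function $M_u$ is within $\varepsilon$ of the indicator of $\varphi(u)$ in $L^1$. So $\varphi_1$ is within $12\varepsilon$ of $\varphi$.

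On $G$ we have $\int(f_u+\varphi_1(u))\le\frac15$. Also $f_u(v)+f_{u'}(u+v)+f_{u+u'}(v)=0$. Hence the indicator of $\varphi_1(u)+\varphi_1(u')+\varphi_1(u+u')$ is at most $\frac35$, which means that $\varphi_1$ is additive.

The biadditive map $\varphi_1(uv)+\varphi_1(u)\varphi_1(v)$ takes values of measure at most $37\varepsilon$. A nonzero bilinear form over $\F_2$ is nonzero on at least a quarter of all pairs. Averaging over finite subspaces of $V$ thus shows that the supremum $Z$ of these values has measure at most $148\varepsilon$. Put $G'=\varphi_1(I)(1+Z)$ and fix $i_0\in I$. Then $u\mapsto G'\varphi_1(u)+(1+G')\mathbf 1_{i_0\in u}$ is an internal homomorphism within $173\varepsilon$ of $\varphi$. This proves the claim.

Consider the internal statement that every $\varphi:V\to D$ is within $200\cdot\operatorname{defect}(\varphi)+1/n$ of a map of defect at most $1/n$. It holds for all standard $n$, and therefore for some infinite $n$. Let $\X(I)$ be the set of maps of defect at most $1/n$.
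\end{proof}

\begin{lemm}\label{lem:weights}
For every internal homomorphism $\xi:2^I\to\B$ there is an internal probability vector $\omega_\xi$ on $I$ with $\omega_\xi(u)\approx\mu(\xi(u))$ for all $u$. For any such vector, the set $I_0=\{i:\omega_\xi(i)<|D|^{-3}\}$ satisfies $\xi(I_0)=0$.
\end{lemm}
\begin{proof}
The Kalton--Roberts theorem \cite{KR83} states that a real function on a Boolean algebra which is additive up to $\varepsilon$ on disjoint pairs is within $O(\varepsilon)$ of an additive function, with an absolute constant. By transfer we get an internal signed vector with the required values. Its negative part is infinitesimal, so we may delete it and normalize.

Suppose that $\kappa=\omega_\xi(I_0)$ is not infinitesimal. Choose $|D|+1$ independent uniform subsets of $I_0$. The weight of the symmetric difference of two of them has mean $\kappa/2$ and variance at most $|D|^{-3}$. By Chebyshev's inequality and a union bound, all these weights can exceed $\kappa/4$ at once. But two of the subsets are mapped to the same representative in $D$, a contradiction.
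\end{proof}

Every internal homomorphism is therefore carried by at most $|D|^3$ points. We fix $I$ with $|I|=|D|^3$, and choose $\omega_\xi$ as an internal function of $\xi\in\X(I)$ by minimizing the error.

\subsection{A Local Rule Without Approximate Fixed Points}
For $s=(s_1,\dots,s_k)\in\N^k$ put $s_0=0$. The \emph{pattern} of $s$ is the list of truth values of the equations $s_i=s_{i'}+j$ for $0\le i,i'\le k$ and $|j|\le30$. A map $F:\N^k\to\N$ is \emph{local} if for each pattern there is a pair $(i,j)$ with $|j|\le30$ such that $F(s)=s_i+j$ for all $s$ with that pattern. In particular, a local map cannot tell which of two distant numbers is larger. For a distribution $\alpha$ on $\N$, let $F\alpha$ be the law of $F$ applied to $k$ independent samples.

\begin{lemm}\label{lem:rule}
There are $k$, a local map $F:\N^k\to\N$ and $\kappa>0$ such that $\|F\alpha-\alpha\|_2^2\ge\kappa$ for every finitely supported distribution $\alpha$ on $\N$.
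\end{lemm}
\begin{proof}
Give $n\in\N$ the weight $\alpha(n)\big(\alpha([n-10,n+10])-\frac12\big)_+$. Any two points of positive weight are at distance at most $20$. Let $\theta(\alpha)\le\frac12$ be the total weight. If it is positive, let $\chi(\alpha)$ be the weighted mean. For $s\in\N^k$ with empirical distribution $\hat\alpha$, define
\[F_k(s)=\begin{cases}
0,&\theta(\hat\alpha)<0.1,\\
(\lfloor\chi(\hat\alpha)\rfloor-3)_+,&0.1\le\theta(\hat\alpha)<0.3,\\
\lfloor\chi(\hat\alpha)\rfloor+3,&0.3\le\theta(\hat\alpha).
\end{cases}\]
This map is local.

Suppose that no $F_k$ works. Then there are $\alpha_k$ with $\|F_k\alpha_k-\alpha_k\|_2\to0$. Pass to a subsequence along which $\theta(\alpha_k)\to\theta$, and write $\chi_k=\chi(\alpha_k)$. Since $\Ex\|\hat\alpha_k-\alpha_k\|_2^2\le1/k$, we have $\theta(\hat\alpha_k)\to\theta$ in probability. If $\theta>0$, then also $\chi(\hat\alpha_k)-\chi_k\to0$ in probability. So the measures $F_k\alpha_k$ concentrate on sets of bounded size, and the $\alpha_k$ concentrate on the same sets. Note that concentration on intervals of length at most $10$ forces $\theta=\frac12$.
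\begin{description}
\item[Case 1] $\theta<0.1$. Then $\alpha_k$ concentrates on $0$, so $\theta=\frac12$.
\item[Case 2] $0.1\le\theta<0.3$. Then $\alpha_k$ concentrates on $[0,(\chi_k-2)_+]$, so $\chi_k\le(\chi_k-2)_++o(1)$. Hence $\chi_k\to0$. Again $\alpha_k$ concentrates on $0$, and $\theta=\frac12$.
\item[Case 3] $\theta\ge0.3$. Then $\alpha_k$ concentrates on $[\chi_k-5,\chi_k+4]$, so $\theta=\frac12$. Consequently it concentrates on $[\chi_k+1,\chi_k+4]$, and $\chi_k\ge\chi_k+1-o(1)$.
\end{description}
Each case is contradictory.
\end{proof}

\subsection{Finding the Atoms}
A \emph{counter} is a homomorphism of the form $s=\xi\circ\ell^{-1}$ from the internal subsets of ${}^*\mathbb Z$ to $\B$. Here $\xi:2^{I'}\to\B$ is an internal homomorphism and $\ell:I'\to{}^*\mathbb Z$ is an internal labelling. Adding $j$ to the labels defines $s+j$, and constant labels give constant counters. Let $[s=s']$ be the complement of $\bigvee_u(s(u)+s'(u))$. It is the largest event on which $s$ and $s'$ agree. For standard $j\ne0$ we have
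\begin{equation}\label{eq:equal}
\begin{gathered}
{}[s=s'][s'=s'']\le[s=s''],\\
[s+j=s'+j]=[s=s'],\qquad[s=s+j]=0.
\end{gathered}
\end{equation}
The last equation is seen by using the residue classes modulo $|j|+1$. We need two further facts.

First, on a hyperfinite family of tuples of counters, the measure of any fixed Boolean combination of events $[s=s'+j]$ is the standard part of an internal function. Indeed, $u\mapsto s(u)+s'(u)$ is additive. Averaging over a finite subspace shows that one of its values covers a third of any given part of its supremum. A greedy internal choice of $n$ values therefore approximates the supremum to within $(2/3)^n$. The fact follows by saturation.

Second, let $s_1,\dots,s_K$ be finitely many counters with nonnegative labels, and let $s_0=0$. The events $[s_i=s_{i'}+j]$ with $|j|\le60$ cut $\B$ into finitely many nonzero cells. The truth values on each cell are those of some point of $\N^K$. To see this, choose an ultrafilter of $\B$ containing the cell. Call $s_i$ and $s_{i'}$ related if $[s_i=s_{i'}+j]$ lies in the ultrafilter for some standard $j$. By \eqref{eq:equal}, this is an equivalence relation and the offsets $j$ are unique and additive. Place the class of $s_0$ at its own offsets, which are nonnegative. Place the other classes far from it and from each other.

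\begin{proof}[Proof of Theorem~\ref{thm:loeb}]
Call a nonzero $q\in\B$ \emph{discrete} if there is an internal homomorphism from some $2^{I'}$ onto the Boolean ring $q\B$. The main point is that a discrete element exists. Suppose that there is none.

The image of each $\xi\in\X(I)$ is a closed subalgebra. By our assumption, $\B$ is relatively atomless over it: no nonzero $q$ satisfies $q\B=q\,\xi(2^I)$. Maharam's lemma \cite[331B]{Fre02} then gives, for every standard $n$, a partition $z_1,\dots,z_n$ of $1$ with
\begin{equation}\label{eq:split}
\mu(z_l\,\xi(u))=\mu(\xi(u))/n\qquad\text{for all }l\text{ and }u.
\end{equation}

A \emph{state} is a pair $(\xi,\ell)$ with $\xi\in\X(I)$ and an internal $\ell:I\to\{0,\dots,|I|\}$, such that $\omega_\xi\le2^{-\ell}$ pointwise. The states form a nonempty hyperfinite set, and each state defines a counter. Take $k,F,\kappa$ from Lemma~\ref{lem:rule}. For a tuple $s$ of $k$ states, define $F(s)$ by patching: on the event where a given pattern occurs, it agrees with the counter $s_i+j$ prescribed by $F$.

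We claim that $F(s)$ is the counter of a state. Write $s_i=(\xi_i,\ell_i)$, and represent $s_0$ by a state with all labels $0$. Take $n=2^{31}$. For a pattern event $q$ with prescribed pair $(i,j)$, choose $z_1,\dots,z_n$ as in \eqref{eq:split} for $\xi_i$. For each $l$ take a copy of $I$, equipped with the map $u\mapsto qz_l\,\xi_i(u)$ and the labels $\ell_i+j$. The disjoint union of these finitely many copies carries an internal homomorphism $\xi$ and a labelling $\ell$ with counter $F(s)$.

By Lemma~\ref{lem:weights} we can discard a null set, embed the remainder in $I$, and represent $\xi$ in $\X(I)$. By \eqref{eq:split}, every internal subset $u$ of one of the copies satisfies $\omega_\xi(u)\le\omega_{\xi_i}(u)/n+o(1)$. So outside a null set,
\[\omega_\xi\le2\omega_{\xi_i}/n\le2^{-\ell_i-30}\le2^{-\ell}.\]
The points with $\ell<0$ form a null set, since $F$ takes values in $\N$. So do the points with $\omega_\xi<|D|^{-3}$. Reset the label to $0$ on all these null sets and on the unused points of $I$. The remaining labels are at most $3\log|D|$. This proves the claim.

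Now consider the payoff
\[\pi(y;s)=\mu[y=F(s)]-\mu[y=s_1]\]
for a state $y$ and a tuple $s$ of $k$ states. By the first fact above, it has an internal lift. Finite symmetric games have symmetric equilibria \cite{Nas51}. We symmetrize $\pi$ in $s$ and apply this by transfer. We obtain an internal distribution $\sigma$ on the states such that
\[\Ex\,\pi(y;s)\le\Ex\,\pi(s'_1;s)\qquad\text{for every state }y,\]
where the entries of the tuples $s$ and $s'$ are independent with law $\sigma$. By the claim we may substitute any value of $F(s')$ for $y$. Averaging gives
\begin{equation}\label{eq:nash}
\begin{split}
\st\Ex\big(&\mu[F(s')=F(s)]-\mu[F(s')=s_1]\\
&-\mu[s'_1=F(s)]+\mu[s'_1=s_1]\big)\le0.
\end{split}
\end{equation}

We evaluate this expectation in another way. Draw a standard number $K$ of independent states from $\sigma$. Then draw the entries of $s$ and $s'$ uniformly from these $K$ states, with replacement. This changes the expectation by $O(k^2/K)$. Fix the $K$ states and one of the cells from the second fact above. On this cell, all four events are decided by the corresponding point of $\N^K$. If $\alpha$ is the empirical distribution of that point, the cell contributes its measure times
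\[\|F\alpha\|_2^2-2\langle F\alpha,\alpha\rangle+\|\alpha\|_2^2\ge\kappa.\]
For large $K$ this contradicts \eqref{eq:nash}. Hence a discrete element exists.

The same argument applies to $q\B$, with the normalized measure, for every $q\ne0$. A maximal disjoint family of discrete elements therefore has total measure $1$. Finite disjoint unions of discrete elements are discrete. So for every standard $\varepsilon>0$, some internal homomorphism into $\B$ has $\varepsilon$-dense image. By Lemma~\ref{lem:weights} it can be taken from $\X(I)$. A member of $\X(I)$ whose image has the least internal covering radius is then surjective.
\end{proof}

\subsection{Finite Models}
\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{thm:equiv}]
Take $\B$ from Proposition~\ref{prop:algebra} and $\xi$ from Theorem~\ref{thm:loeb}, and put $\omega=\omega_\xi$. Here ``almost all'' means all points outside an internal set of infinitesimal weight. Choose $I_p\in2^I$ with $\xi(I_p)=p$.

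Let $g\in S^{\pm1}$. Choose an internal map $\Theta:2^I\to2^I$ with $\xi(\Theta u)=\xi(u)^g$, and put $\varphi_i(u)=\mathbf 1_{i\in\Theta u}$. For almost all $i$, the identities
\begin{gather*}
\varphi_i(u+v)=\varphi_i(u)+\varphi_i(v),\qquad\varphi_i(u+I)=\varphi_i(u)+1,\\
\varphi_i(uv+z)=\varphi_i(u)\varphi_i(v)+\varphi_i(z)
\end{gather*}
fail with infinitesimal probability for uniform $u,v,z$. A Boolean function that fails the first identity with probability $\varepsilon$ is within $O(\varepsilon)$ of a linear function \cite{BLR93}. That linear function satisfies the other two identities with probability $\approx1$, and hence always. So it is evaluation at a point $\pi_g(i)$.

It follows that $\xi(u)^g=\xi(\pi_g^{-1}u)$ outside an infinitesimal fraction of the sets $u$. Writing $u=(u+v)+v$ extends this to all $u$. For a word $w=g_1\cdots g_n$ put $\pi_w=\pi_{g_1}\circ\dots\circ\pi_{g_n}$, so that $\xi(u)^w=\xi(\pi_w^{-1}u)$.

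A uniform subset separates two distinct points with probability $\frac12$. Hence, if $w$ fixes all elements below $\xi(A)$, then $\pi_w$ fixes almost all points of $A$. We thus find an internal set $G$ of weight $\approx1$ on which $\pi_{g^{-1}}\pi_g$ is the identity for all $g$, and on which no relation of $\Pi$ is violated. Here $p^w$ is read as the indicator of $\pi_w^{-1}I_p$.

The maps $\pi_g$ are injective on $G$, and the action preserves $\mu$. So $\omega(\pi_gu)\approx\omega(u)$ for every internal $u\subseteq G$. Apply this to the set where $\omega\circ\pi_g>\omega$ and to its complement in $G$. This gives $\sum_{i\in G}|\omega(\pi_gi)-\omega(i)|\approx0$. For the level sets $\Omega_\theta=\{i:\omega(i)>\theta\}$ we conclude that
\[\int_0^1\Big(|\Omega_\theta\setminus G|+\sum_{g\in S^{\pm1}}|\{i\in\Omega_\theta\cap G:\pi_gi\notin\Omega_\theta\}|\Big)\,d\theta\approx0,\]
whereas $\int_0^1|\Omega_\theta|\,d\theta=1$. So for some $\theta$ the set $\Omega=\Omega_\theta$ is nonempty and the first integrand is $o(|\Omega|)$.

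For $g\in S$, we can therefore change $\pi_g$ and $\pi_{g^{-1}}$ on $o(|\Omega|)$ points so that they become mutually inverse permutations of $\Omega$. The right action $i\cdot w=\pi_w^{-1}(i)$ and the sets $I_p\cap\Omega$ form a hyperfinite $\varepsilon$-model with infinitesimal $\varepsilon$. By transfer, $\Pi$ has a finite $\varepsilon$-model for every standard $\varepsilon>0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:index}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Suppose that the matroids which are not almost entropic can be enumerated. By clearing denominators and using Lemma~\ref{lem:expansion}, we can then enumerate the rational vectors outside $\cone$, uniformly in $E$.

Given a Turing machine, compute $\Pi$ as in Lemma~\ref{lem:marked}. Let $Q$ be the compact rational polytope of polymatroids that solve $\Sigma(\Pi)$. By Theorem~\ref{thm:equiv}, the machine runs forever if and only if $Q\cap\cone=\emptyset$.

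For nonempty $A\subseteq E$, the function $B\mapsto\min(1,|A\cap B|)$ is entropic. These functions form a basis of the space of set functions that vanish at $\emptyset$. They therefore generate a rational cone $K\subseteq\cone$ with nonempty interior $K^\circ$. If $v\notin\cone$, then $v-K^\circ$ is disjoint from $\cone$. As $v$ runs over the rational vectors outside $\cone$, these open sets cover the complement of $\cone$.

By compactness, $Q\cap\cone=\emptyset$ if and only if finitely many of these sets cover $Q$. For a given finite family, this can be decided by linear programming. So the machines that run forever could be enumerated, which is false.

(b) Otherwise we could enumerate the matroids that are not almost entropic by searching for a violated inequality.

(c) An algorithm for Problem~\ref{prob} would enumerate all pairs $(\ell,\theta)$ in which the rational number $\theta$ exceeds the maximum for $\ell$. The inequalities $\ell(h)\le\theta h(E)$ are valid on $\cone$. By separation, every polymatroid outside $\cone$ violates one of them. This contradicts (b).
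\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Given a matroid $(E,r)$, take one receiver $(i,C\setminus\{i\})$ for each circuit $C$ and each $i\in C$. We show that the broadcast rate is at least $|E|-r(E)$, with equality if and only if $r$ is almost entropic. An approximation algorithm would eventually detect every strict inequality, which contradicts Theorem~\ref{thm:main}(a).

Consider a code with $q^\beta$ codewords. Let $h$ be the entropy function of a uniform element of its largest fibre, divided by $\log q$. Then $h\in\cone$ and $h(E)\ge|E|-\beta$. Singletons have rank at most $1$, and $i\preceq C\setminus\{i\}$ for each receiver. Hence $h(A)\le r(A)$ and $h(E|A)\le r(E)-r(A)$ for all $A$. It follows that
\[0\le r(A)-h(A)\le\beta-(|E|-r(E)).\]
This proves the lower bound, and shows that equality forces $r\in\cone$. If errors are allowed, apply the same argument to the message vectors which all receivers decode correctly.

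Conversely, let $r\in\cone$ and $\eta>0$. Choose a distribution with rational probabilities whose entropies are within $\eta$ of $r$. For a large suitable $N$, let $Z$ be the set of all functions on $[N]$ with this law. Then $|Z|\ge2^{N(r(E)-2\eta)}$. Each coordinate takes at most $q=\lceil2^{N(1+\eta)}\rceil$ values, so we may regard $Z$ as a subset of $(\mathbb Z/q)^E$.

For each receiver, the known coordinates leave at most $2^{2\eta N}$ values for the wanted one. Keep a most frequent value in each fibre, for one receiver after another. This leaves a set $Z'$ of size $2^{N(r(E)-O(\eta))}$ on which all receivers can decode. They can also decode on every translate of $Z'$. With positive probability, $O(Nq^{|E|}/|Z'|)$ random translates cover $(\mathbb Z/q)^E$. Sending the index of a translate that contains the message vector gives a code of rate $|E|-r(E)+O(\eta)$ as $N\to\infty$.
\end{proof}

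\begin{rmrk}
The ground set is part of the input throughout, and the proof gives no estimate for the distance between $Q$ and $\cone$. It also depends on the nonlinear equations (S5). It therefore leaves open whether the capacity achievable by linear codes can be approximated.
\end{rmrk}

\end{document}
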